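\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}

\title[X-ray transforms analytic only in the direction]{On the injectivity of X-ray transforms which are analytic only in the direction variable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

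\begin{abstract}
We prove a support theorem for the X-ray transform over a general family of curves, with matrix weights and attenuations, in dimension three or higher. The curves, weights and attenuations are assumed to be analytic in the direction variable, but only smooth in the position. No convex foliation, curvature bound or reversibility is required, and the data may be confined to a small aperture. It follows that all such weighted transforms are injective on simple manifolds, Riemannian or Finsler, and that tensor tomography of every order holds on every smooth simple magnetic system of dimension at least three.
\end{abstract}

\maketitle

\section{Introduction}

The weighted X-ray transform sends a function $f$ on a manifold to the integrals
\[
\int \phi(\gamma(t),\dot\gamma(t))\, f(\gamma(t))\, dt
\]
over a family of curves $\gamma$. The curves may be geodesics, rays in an anisotropic or moving medium, or paths of charged particles, and the weight $\phi$ may account for absorption or polarisation. The first question about such a transform is whether it is injective.

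Smooth microlocal analysis answers this question up to a finite dimensional space. Without conjugate points the normal operator is an elliptic pseudodifferential operator. Holman and Uhlmann \cite{HU} described it in the presence of conjugate points, and proved under suitable hypotheses that the weighted geodesic transform in dimension $n\geq3$ is stably invertible modulo a finite dimensional kernel. Something more is needed to remove the kernel, since Boman \cite{Bo} found a smooth positive weight for which even the planar transform is not injective.

Three methods have been used for this.
\begin{enumerate}[(a)]
\item Energy identities go back to Mukhometov \cite{Mu}. They apply to special weights, and for tensors or magnetic flows they have usually required curvature conditions \cite{DPSU,PS,Be}.
\item Analytic microlocal analysis gives support theorems for general curves and weights \cite{BQ,FSU,Kr,KS,MST}, provided these are analytic in all variables.
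\item The method of Uhlmann and Vasy \cite{UV,PSUZ} allows smooth curves and weights when $n\ge3$. It requires a strictly convex foliation, and uses curves in all directions tangent to the leaves. Simple manifolds need not have such a foliation \cite{La}.
\end{enumerate}
The recent preprints \cite{T1,T2} treat tensor tomography for the geodesic flow of a smooth Riemannian metric, including local results on surfaces. We have been able to consult only excerpts of them. We use nothing from them, and claim no novelty for the unattenuated geodesic case of our results.

In physical problems the dependence on the direction is usually given by an explicit formula, while the dependence on the position describes the medium and has no reason to be analytic. We show that analyticity in the direction is enough when $n\geq3$.

There are two main results. Theorem~\ref{contthm} concerns a solution of a transport equation which is defined near a single direction and vanishes on one side of a hypersurface that is strictly convex in that direction. It states that the solution extends analytically to the whole sphere of directions. Theorem~\ref{mainthm} is the resulting support theorem. For a nonvanishing weight it says that if the transform of $f$ vanishes on a connected open family of curves without conjugate points, one of which misses $\supp f$, then $f$ vanishes on all of these curves. This is the conclusion of the analytic theory, with no analyticity in the position. The theorem also covers tensor fields modulo potentials. Corollary~\ref{simplecor} gives injectivity on all simple systems, including the magnetic ones of \cite{DPSU}, and Corollary~\ref{convexcor} allows conjugate points of any type.

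Several ideas in the proof have precedents. The use of partial analyticity is modelled on unique continuation theorems for wave equations \cite{Ta,RZ}. Complexifying the direction comes from twistor theory \cite{Le,BP}. Lemma~\ref{aperture} is a local relative of the Carleman estimate in \cite{PS}. Lemmas~\ref{extension}, \ref{circles} and \ref{ucp} are analogues of results on CR functions \cite{HT,DN}, and the weighted estimates are in the style of \cite{Sj}. What we add is a way to carry the complex continuation back to the real directions (Lemma~\ref{wedge}), and then across the directions in which the hypersurface is not convex.

\section{Preliminaries}

Let $N$ be a smooth manifold of dimension $n$ without boundary, and let $\pi:SN=(TN\setminus0)/\R_+\to N$ be its bundle of directions. Coordinates $x$ on $N$ identify the fibres with $S^{n-1}$, and changes of coordinates act projectively on them. We write $d=n-1$ and use $q\in\R^d$ for analytic coordinates on a fibre.

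\begin{definition}
{\bf (Fibre-analytic functions)} A function on an open subset of $SN$ is fibre-analytic if it is locally the restriction of a smooth function of $(x,q)\in\R^n\times\C^d$ which is holomorphic in $q$. A vector field is fibre-analytic if its coefficients are.
\end{definition}

\noindent The following hypothesis is in force throughout.

\begin{assumption}\label{basic}
We have $n\geq3$. The vector field $X$ on $SN$ is real and fibre-analytic, and $a(x,v)=d\pi\,X(x,v)$ is a positive multiple of $v$. The attenuation $A$ is a fibre-analytic function on $SN$ with values in the complex square matrices.
\end{assumption}

\noindent The generators of the geodesic, magnetic and Gaussian thermostat flows of any smooth metric satisfy this. So do the geodesic flows of Finsler metrics which are analytic in the velocity. Our subject is the system
\begin{equation}\label{transport}
(X+A)u=F .
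\end{equation}
We shall freely divide it by nonvanishing fibre-analytic functions.

\begin{lemma}\label{interp}
A smooth function $u(x,q)$ satisfying $\|\p_q^\alpha u\|_{L^2_{x,q}}\le C^{|\alpha|+1}\alpha!$ on an open set is fibre-analytic there.
\end{lemma}

\begin{proof}
Expand $u$ in Legendre polynomials on a small cube in $q$. The coefficients $c_\alpha(x)$ are $O(e^{-\delta|\alpha|})$ in $L^2$ and bounded in every $C^k$. By interpolation they are $O(e^{-\delta|\alpha|/2})$ in every $C^k$. The series therefore converges, with all derivatives, on a fixed complex neighbourhood of the cube.
\end{proof}

In the rest of this section $z=(x,q)\in\R^n\times\C^d$, and $X=a\cdot\p_x+b\cdot\p_q$ has coefficients holomorphic in $q$. For a constant $\alpha\in\C^d$ put
\[
L=X+\alpha\cdot\p_{\bar q},\qquad \bar LL=\cH+D,\qquad D=(\bar La)\cdot\p_x+(\bar Lb)\cdot\p_q .
\]
Thus $\cH$ is the pure second order part of $\bar LL$. It is a real operator with nonnegative coefficient matrix.

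Let $\Phi(z)$ be real. The operators $h\p_x$, $h\p_q$, $h\p_{\bar q}$, conjugated by $e^{-\Phi/h}$, have semiclassical symbols $\omega$, $\zeta$, $l$. At the covector $\theta$ these are given by
\[
d\Phi+i\theta=\omega\cdot dx+\zeta\cdot dq+l\cdot d\bar q .
\]
We use the same letters for the conjugated operators. We write $\xi$ and $\vartheta$ for the parts of $\theta$ dual to $x$ and $q$, so that $\omega=\Phi_x+i\xi$. On $\Sigma_\Phi=\{l=0\}$ we have $\zeta=2\Phi_q$, and the symplectic form restricts to
\begin{equation}\label{form}
\im(d\omega\wedge dx+d\zeta\wedge dq).
\end{equation}
This is nondegenerate exactly when the matrix $\Phi_{q\bar q}$ is.

For a symbol $p$ let $[p]=\frac1i\{\bar p,p\}$, the principal symbol of $h^{-1}[P^*,P]$. Computing the commutator of $hL+L\Phi$ with its adjoint gives, on $\Sigma_\Phi$,
\begin{equation}\label{bracket}
[a\cdot\omega+b\cdot\zeta+\alpha\cdot l]=-2\cH\Phi-2\re\,(\omega\cdot dx+\zeta\cdot dq)(D).
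\end{equation}

Suppose that $\Phi_{q\bar q}$ is nondegenerate, and that near $\Sigma_\Phi$ the symbol $p$ is a function of $(x,q,\omega,\zeta)$, holomorphic in $(q,\zeta)$ and affine in $\omega$. Then $\{p,l_j\}=0$. At each point of $\Sigma_\Phi$ there is a unique $\alpha$ with $\{p+\alpha\cdot l,\bar l_j\}=0$ for all $j$, and it is affine in $\xi$. For this $\alpha$ the Hamilton field of $p+\alpha\cdot l$ is tangent to $\Sigma_\Phi$, so
\begin{equation}\label{reduction}
[p+\alpha\cdot l]=[\,p|_{\Sigma_\Phi}],
\end{equation}
where the bracket on the right is taken with respect to \eqref{form}. If $\Phi_{q\bar q}>0$, the left side is a concave quadratic function of $\alpha$, and \eqref{reduction} is its maximum.

\begin{lemma}\label{carleman}
Let $P$ have a scalar symbol $p$ which is a linear combination of the components of $\omega$ and $\zeta$, with coefficients that are symbols bounded with all derivatives. Suppose there are $\mu,c>0$ and an affine function $\alpha(\xi)$ such that
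\[
[p+\alpha\cdot l]+\mu|p|^2\geq c\la\xi\ra^2\quad\text{on }\Sigma_\Phi\text{ over the point }z_0 .
\]
Then for small $h$ and $W$ supported near $z_0$,
\[
h^{1/2}\|\la hD_x\ra\la hD_q\ra W\|\lesssim\|PW\|+\sum_j\|\la hD_x\ra l_jW\| .
\]
\end{lemma}

\begin{proof}
The symbol $s=[p+\alpha\cdot l]+\mu|p|^2$ and its derivatives are $O(\la\xi\ra^2\la\vartheta\ra^2)$. Over $z_0$ we have $s\ge \la\xi\ra^2(c-C|l|-C|l|^2)$. Hence $s+\mu'\la\xi\ra^2|l|^2\geq c'\la\xi\ra^2\la\vartheta\ra^2$ for large $\mu'$, and this persists near $z_0$. Apply G\aa rding's inequality \cite{Zw}, together with $([P_\alpha^*,P_\alpha]W,W)\le\|P_\alpha W\|^2$ for $P_\alpha=P+\alpha(hD_x)\cdot l$.
\end{proof}

Now let $\rho(z)$ be real. For $\xi\in\R^n$ set
\[
\Omega_\xi=(\tfrac12\rho_x+i\xi)\cdot dx+\rho_q\cdot dq,\qquad \cL(\xi,\alpha)=\cH\rho+2\re\Omega_\xi(D).
\]

\begin{definition}\label{concave}
{\bf (Concave points)} Suppose that $\rho_q\ne0$ and that $\re a$, $\im a$ are linearly independent at $z_0$. We call $\rho$ concave at $z_0$ if one of the following holds there.
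\begin{enumerate}[(i)]
\item The form $\rho_{q\bar q}$ takes a negative value on $\ker\rho_q$.
\item No real $\xi\neq0$ with $\xi\cdot a=0$ has $\xi\cdot\p_qa\in\C\rho_q$. Moreover, whenever $\Omega_\xi(X)=0$ there is $\alpha$ with $L\rho=0$ and $\cL(\xi,\alpha)<0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{extension}
Let $X$, $A$, $F$ be smooth and holomorphic in $q$ near $z_0$, and let $\rho$ be concave at $z_0$. A smooth solution of \eqref{transport} which is holomorphic in $q$ on $\{\rho<\rho(z_0)\}$ extends as such a solution to a neighbourhood of $z_0$.
\end{lemma}

\begin{proof}
We may assume $\rho(z_0)=0$. In case (i) this is the theorem of Hartogs and Levi. One Hartogs figure serves for all nearby $x$, and the Cauchy integral depends smoothly on $x$. So assume that (ii) holds and (i) does not.

\emph{Step 1: reduction to a strictly pseudoconvex fibre.} We have
\[
\cL=2\re\big(i(\xi\cdot\p_qa)\cdot\bar\alpha\big)+O(1+|\xi|+|\alpha|^2).
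\]
For large $\xi$ with $\Omega_\xi(X)=0$, the restriction of $\xi\cdot\p_qa$ to $\ker\rho_q$ has norm at least $c|\xi|$. We may add to $\bar\alpha$ any vector of $\ker\rho_q$ without changing $L\rho$, and we take one whose length is a small multiple of $|\xi|$. Using compactness for bounded $\xi$, we find for every $\xi$ with $\Omega_\xi(X)=0$ an $\alpha$ such that
\begin{equation}\label{uniform}
L\rho=0,\qquad |\alpha|\le C\la\xi\ra,\qquad \cL(\xi,\alpha)\leq-c\la\xi\ra^2 .
\end{equation}
This survives the addition of a small multiple of $|q-q_0|^2$ to $\rho$. We may therefore assume that $\rho_{q\bar q}>0$ on $\ker\rho_q$.

In the space of the variables $(x,q,\omega,\zeta)$ consider
\[
\Lambda=\{\rho=0,\ \omega=\tfrac12\eta\rho_x+i\xi,\ \zeta=\eta\rho_q\ :\ \eta>0,\ \xi\in\R^n\}.
\]
By strict pseudoconvexity \eqref{form} is nondegenerate on $\Lambda$. Near $\eta=1$, $\Lambda$ is the smooth limit as $\mu\to\infty$ of the manifolds $\Sigma_{\Phi_\mu}$ with $\Phi_\mu=(\rho+\mu\rho^2)/2$. On these $\rho=(\eta-1)/2\mu$, and $\Phi_\mu$ is strictly plurisubharmonic in $q$ at $z_0$ for large $\mu$.

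Put $p_X=a\cdot\omega+b\cdot\zeta$. By \eqref{bracket} and \eqref{reduction}, over $z_0$,
\[
[\,p_X|_{\Sigma_{\Phi_\mu}}]=\max_\alpha\big(-\cL(\xi,\alpha)-2\mu|L\rho|^2\big).
\]
Using \eqref{uniform} and letting $\mu\to\infty$, we obtain
\begin{equation}\label{positive}
[\,p_X|_\Lambda]\geq c\la\xi\ra^2\quad\text{over }z_0,\text{ where }p_X=0 .
\end{equation}
By homogeneity this holds for each fixed $\eta>0$, with $c$ depending on $\eta$.

\emph{Step 2: Taylor coefficients.} Assume $\rho_{q_1}\neq0$. Move $z_0$ a short distance along the inward normal in the $q_1$-plane to a point $z_*$. For $z$ near $z_*$ let $z+w(z)e_1$ be the nearest point of $\{\rho=0\}$ in the $q_1$-plane through $z$, and put $\Phi=-\log|w|$.

At that point $\kappa=\rho_{q_1}w$ is positive. Differentiating $\rho(z+we_1)=0$ gives $d\Phi=d\rho/2\kappa$, so $\zeta_1=1/w$ on $\Sigma_\Phi$. Consequently the map
\begin{equation}\label{canonical}
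(x,q,\omega,\zeta)\mapsto(x,q+e_1/\zeta_1,\omega,\zeta),
\end{equation}
which preserves \eqref{form}, takes $\Sigma_\Phi$ onto an open subset of $\Lambda$. In particular $\Phi_{q\bar q}$ is nondegenerate.

Let $p$ be the pull-back of $p_X$ by \eqref{canonical}. By \eqref{reduction} and \eqref{positive}, $p$ satisfies the inequality in Lemma~\ref{carleman} at $z_*$. Here we use that the bracket is quadratic in $\xi$, and that $\xi\mapsto p$ maps onto $\C$. The inequality remains true for the weight $\Phi'=\Phi+\delta|z-z_*|^2$ with $\delta$ small. From now on $\omega,\zeta,l$ refer to $\Phi'$.

Let $\chi$ be a cutoff with small support, equal to $1$ near $z_*$. For $g$ smooth and holomorphic in $q$ on $\{\rho<0\}$, put
\[
g_k=\p_{q_1}^kg/k!,\qquad h=1/(k+1),\qquad \hat g=\chi e^{-\Phi'/h}g_k .
\]
By Cauchy's estimates, $g_k$ and its derivatives are $O(e^{k(\Phi+\delta')})$ for every $\delta'>0$. Terms in which $\chi$ is differentiated are therefore $O(e^{-ck})$, and we call such terms negligible. In particular $l_j\hat g$ is negligible. So is $\hat F$, because $F$ is holomorphic on a much larger disc.

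\emph{Step 3: the equation for $\hat u$.} Let $\sigma$ run over a fixed circle about $q_{0,1}$, whose radius is much larger than $|w|$ but small enough that the coefficients are holomorphic on the closed disc. For $g^\sigma=g/(\sigma-q_1)$, Leibniz's rule gives
\[
\big((\sigma-q_1)h\p_{q_1}-1\big)g^\sigma_k=h\p_{q_1}g_k .
\]
The symbols $(\sigma-q_1)\zeta_1-1$ and $l$ are jointly elliptic over $\supp\chi$. A left parametrix for this system shows that $\widehat{g^\sigma}=Q_\sigma\hat g+O(h\|\hat g\|)$ up to negligible terms, uniformly in $\sigma$. Here $Q_\sigma$ has a bounded symbol, equal to $\zeta_1/((\sigma-q_1)\zeta_1-1)$ near $l=0$.

If $c$ is one of the coefficients, Cauchy's formula in $\sigma$ now gives
\[
\widehat{cg}=\operatorname{Op}(\tilde c)\hat g+O(h\|\hat g\|)+O(e^{-ck}),
\]
with $\tilde c=c(x,q+e_1/\zeta_1)$ near $l=0$. Apply this to each term of $h(X+A)u=hF$. We obtain an operator $P$ as in Lemma~\ref{carleman}, with symbol $p$ near $l=0$, such that
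\[
\|P\hat u\|\lesssim h\|\la hD_x\ra\la hD_q\ra\hat u\|+e^{-ck}.
\]
Lemma~\ref{carleman} yields $\|\hat u\|\lesssim e^{-c'k}$.

Thus $u_k=O(e^{k(\Phi(z_*)-c'')})$ in $L^2$ near $z_*$. Every $C^j$ norm of $u_k$ is $O(e^{Ck})$ with $C$ independent of $j$, so by interpolation the same bound holds in every $C^j$, with $c''/2$ in place of $c''$. The Taylor series of $u$ in $q_1$ therefore converges on a neighbourhood of $z_0$. The equation holds there by analytic continuation.
\end{proof}

\section{Continuation in the direction variable}

In this section $y$ is a smooth function near $p\in N$ with $y(p)=0$ and $dy(p)\neq0$, and $e\in S_pN$ satisfies
\begin{equation}\label{convex}
Xy(p,e)=0,\qquad X^2y(p,e)<0 .
\end{equation}
The source $F$ is fibre-analytic on the whole fibres over a neighbourhood of $p$. The function $u$ is a smooth solution of \eqref{transport} defined only near $(p,e)$, and it vanishes for $y\leq0$. Then $F=0$ for $y\le0$, by analyticity in the fibre.

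We first show that $u$ is analytic in the direction near $e$.

\begin{lemma}\label{aperture}
The function $u$ is fibre-analytic near $(p,e)$.
\end{lemma}

\begin{proof}
Take coordinates $(t,x')$ centred at $p$ with $e=\p_t$, and let $q=dx'/dt\in\R^d$. We may assume $X=\p_t+q\cdot\p_{x'}+b\cdot\p_q$.

For a large parameter $\lambda$ put $\la\eta\ra=(\lambda^2+|\eta|^2)^{1/2}$ and $J=\la D_q\ra$. Let $\Psi^m$ be the class of pseudodifferential operators in $q$, depending smoothly on $x$, of order $m$ with respect to $\la\eta\ra$. Let $\Psi^m_j$ consist of sums of operators in $\Psi^m(J^{-1}\p_{x'})^\beta$ with $|\beta|\le j$. Write $|U|=\|U\|+\|J^{-1}\p_{x'}U\|$.

\emph{Step 1: an estimate for compactly supported functions.} Fix a large $\Lambda$ and a small neighbourhood $O$ of $(p,e)$ on which $\Lambda|t|\le1$. Let $\varphi\ge0$ satisfy $X\varphi=0$ in $O$ and be small in $C^K$, where $K$ is fixed and large. Let $\tau$ be even with $\tau_0\le\tau\leq\lambda/R$, and put $\psi_\tau=\tau\Lambda t^2-\lambda\varphi$. We claim that, if $\tau_0$ and $R$ are large, then for $w\in C_c^\infty(O)$
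\begin{equation}\label{onestep}
|e^{\psi_\tau}J^\tau w|\leq C\|e^{\psi_\tau}J^\tau(X+A)w\|+C\lambda^2|e^{\psi_{\tau-2}}J^{\tau-2}w| ,
\end{equation}
with $C$ independent of $\tau$, $\lambda$ and $\varphi$.

The symbol $M=\la\eta\ra^\tau$ is a polynomial. Cauchy's inequality on polydiscs of radius $c|\alpha|\la\eta\ra/\tau$ gives $|\p^\alpha M/M|\le(C\tau/|\la\eta\ra|)^{|\alpha|}$ in a region $|\im\eta|\le c\la\re\eta\ra$. If $g$ is analytic in $q$, then $J^\tau g=\operatorname{Op}(\tilde g)J^\tau$ with
\[
\tilde g=\sum_\alpha\frac{\p^\alpha M}{M}\,\frac{D_q^\alpha g}{\alpha!}.
\]
For large $R$ the terms decrease geometrically, and the sum is a uniformly bounded symbol, holomorphic in that region. A shift of contour shows that conjugation by $e^{-\lambda\varphi}$ changes an operator in $\Psi^m$ with such a symbol by an element of $\lambda\Psi^{m-1}$.

Let $H$ be the Hamilton field of the real symbol of $-iX$, and let $\xi$ be dual to $x'$. After cutting off the symbols away from $O$, we obtain for $U=e^{\psi_\tau}J^\tau w$
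\[
e^{\psi_\tau}J^\tau(X+A)w=(X_0+\tau S+\tau\lambda T)U+O(\|U\|).
\]
Here $X_0$ is the skew part of $X$, the operator $T\in\Psi^{-1}_1$ is scalar, and $S\in\Psi_1^0$ is symmetric with symbol
\[
s=-H\log\la\eta\ra-2\Lambda t .
\]
Split $T=T_s+T_a$ into symmetric and skew parts. Since $\tau\le\lambda$,
\[
[S+\lambda T_s,\ X_0+\tau\lambda T_a]=[S,X_0]\mod\lambda\Psi_2^{-1}.
\]
Expanding the square, we get
\[
\|(X_0+\tau S+\tau\lambda T)U\|^2\geq\tau\big(([S,X_0]+4S^2)U,U\big)-C\tau\lambda\,|U|\,|J^{-1}U| .
\]

We have $H\eta=-\xi+O(|\eta|)$ and $H^2\eta=O(|\xi|+|\eta|)$. So the symbol of $[S,X_0]+4S^2$ is
\[
\frac{|H\eta|^2+\eta\cdot H^2\eta}{\la\eta\ra^2}-2(s+2\Lambda t)^2+2\Lambda+4s^2\ \geq\ \frac{|\xi|^2}{2\la\eta\ra^2}+1
\]
when $\Lambda$ is large. It is a positive definite quadratic form in $(1,\xi/\la\eta\ra)$. G\aa rding's inequality in $q$, applied to the vector $(U,J^{-1}\p_{x'}U)$, bounds the quadratic form of this operator below by $c|U|^2$.

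The error $O(\|U\|)$ is absorbed when $\tau_0$ is large. Finally $|J^{-1}U|^2\lesssim|U|\,|J^{-2}U|$ and $|J^{-2}U|\lesssim|e^{\psi_{\tau-2}}J^{\tau-2}w|$. This proves \eqref{onestep}.

Now put $\|w\|_\tau=\sum_{|\alpha|\le\tau}\lambda^{\tau-|\alpha|}\|e^{-\lambda\varphi}\p_q^\alpha w\|$. Each operator $\lambda^{\tau-|\alpha|}\p_q^\alpha J^{-\tau}$ is a product of $\tau/2$ operators which are uniformly bounded in the weighted norm. Iteration of \eqref{onestep} therefore gives
\begin{equation}\label{iterated}
\|w\|_\tau\le C^\tau\|(X+A)w\|_\tau+(C\lambda)^\tau\|w\|_{H^{\tau_0}} .
\end{equation}

\emph{Step 2: removal of the cutoff.} Let $I$ be the first integral of $X$ equal to $|x'|^2+|q|^2$ at $t=0$. By \eqref{convex}, the set $\{I\le2r\}\cap\supp u$ is compact in $O$ for small $r$. Put $r_j=(2-2^{-j})r$ and $\lambda_j=4^{Kj}R_1\tau$, where $R_1\ge R$.

Choose first integrals $\varphi_j\geq0$, uniformly small in $C^K$, which vanish for $I\le r_j$ and are at least $c2^{-Kj}$ for $I\geq(r_j+r_{j+1})/2$. Choose cutoffs $\chi_j$ equal to $1$ for $I\le(r_j+r_{j+1})/2$ and supported in $I<r_{j+1}$, whose derivatives of order $k\le\tau+1$ are bounded by $(C2^j\tau)^k$ \cite[Theorem 1.4.2]{Ho}. Let
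\[
N_j=\sum_{|\alpha|\le\tau}\lambda_j^{\tau-|\alpha|}\|\p_q^\alpha u\|_{L^2(I\le r_j)} .
\]
Apply \eqref{iterated} to $w=\chi_ju$, for which $(X+A)w=\chi_jF+(X\chi_j)u$. This gives
\[
N_j\le(C\lambda_j)^{\tau+\tau_0}+C^\tau\lambda_j\,e^{-c2^{Kj}R_1\tau}N_{j+1}.
\]
Fix $R_1$ so large that the coefficient of $N_{j+1}$ is at most $4^{-3K\tau}$ for all $j$ and $\tau$. Since $u$ is smooth, $N_j\le C_\tau4^{Kj\tau}$. Letting $j\to\infty$ we get $N_0\le(C'\tau)^{\tau+\tau_0}$ for all even $\tau\geq\tau_0$, and Lemma~\ref{interp} applies.
\end{proof}

We now move into the complex domain. Take $y$ as the last coordinate $x^n$, and normalise $X=v\cdot\p_x+b\cdot\p_v$ with $v\in S^{n-1}$. For $x$ near $p$ and small $r$, the coefficients and $F$ are holomorphic on
\[
\Sph_r=\{v\in\C^n:\ v\cdot v=1,\ |\im v|<r\}.
\]
A real $2$-plane $\Pi$ determines the complex great circle $C_\Pi=\Sph_r\cap(\Pi\otimes\C)$. This is an annulus, divided into two halves by its real circle. Each nonreal $v$ lies on exactly one of these, namely the one with $\Pi=\operatorname{span}(\re v,\im v)$. A plane or a real direction is called \emph{transversal} if $dy$ does not vanish on it. If $\Pi$ is transversal, then $v_n\neq0$ at the nonreal points of $C_\Pi$.

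By an \emph{element} we mean a germ of a smooth solution of \eqref{transport} which is holomorphic in $v$ and vanishes for $y\leq0$. Continuation along a path in a fibre is unique, and takes elements to elements.

We shall apply Lemma~\ref{extension} by sweeping. Suppose that each point of a region is the end of a path in a fibre, starting in the domain of a given element. Suppose the paths depend continuously on their ends, and that an initial segment of a path is again one of the paths. Call a point \emph{bad} if the element does not continue along its path. The bad points form a closed subset of $\{y\ge0\}$, and off this set the continuation is single valued. If $\rho$ increases strictly along the paths, then by Lemma~\ref{extension} the minimum of $\rho$ on the bad set cannot be attained at an interior point of the region where $\rho$ is concave.

\begin{lemma}\label{circles}
Let $\Pi_0$ be transversal. An element at $(p,v)$, with $v\in C_{\Pi_0}$ nonreal, continues along every path in the nonreal part of $C_{\Pi_0}$.
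\end{lemma}

\begin{proof}
Near a nonreal point use smooth coordinates $(x,\Pi,z)$, where $z$ is holomorphic on each $C_\Pi$. It suffices to continue an element from the centre of a nonreal closed disc $\{|z|\le1\}\subset C_{\Pi_0}$ to its interior.

Let $\kappa(x,\Pi)$ be a large multiple of the squared distance to $(p,\Pi_0)$, so that the element is defined on $\{\kappa\le1,\ |z|\le r_0\}$ for some $r_0>0$. On $\{\kappa\le1,\ r_0\le|z|\le1\}$ use radial paths in $z$ and the function
\[
\rho=y/\eps+\kappa-\varpi(z),\qquad\varpi=e^{-\Lambda|z|^2}-e^{-\Lambda}.
\]
A bad point with $\rho<0$ is interior to this region, and $\rho<0$ at $(p,\Pi_0,z)$ for $|z|<1$. So it is enough to verify Definition~\ref{concave}(ii).

If $\xi\neq0$ is real and $\xi\cdot v=0$, then $\xi$ annihilates $\Pi$. The covector $\xi\cdot dv$ is then nonzero and vanishes along $C_\Pi$, whereas $\rho_q$ does not vanish along $C_\Pi$. This is the first condition.

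For the second, take $\alpha\cdot\p_{\bar q}=\lambda\p_{\bar z}$, tangent to $C_\Pi$. The equation $L\rho=0$ gives
\[
|\lambda|=\frac{|v_n|+O(\eps)}{\eps|\varpi_z|}.
\]
The $x$-component of $D$ is $\bar\lambda\,\p_zv\in\Pi\otimes\C$, and $\Omega_\xi(X)=0$ bounds the restriction of $\xi$ to $\Pi$ by $C/\eps+O(1)$. Hence
\[
\cL\le-\varpi_{z\bar z}|\lambda|^2+C_0|\lambda|/\eps+O(1/\eps),
\]
with $C_0$ independent of $\Lambda$. Since $\varpi_{z\bar z}/|\varpi_z|\geq\Lambda r_0-1/r_0$, we get $\cL<0$ by choosing first $\Lambda$ large and then $\eps$ small.
\end{proof}

Near $(p,v_1)$, for a transversal real direction $v_1$, equation \eqref{transport} has a unique solution vanishing for $y\le0$. It is smooth, and we denote it by $u^\sharp$. The next lemma is the central step of the proof.

\begin{lemma}\label{wedge}
Let $v_0$ and $v_1\neq\pm v_0$ be real, with $v_1$ transversal, and suppose an element is given at $(p,v_0)$. Then $u^\sharp$ is fibre-analytic at $(p,v_1)$. It is the continuation of the given element along both paths obtained by pushing the shorter arc from $v_0$ to $v_1$ into one of the halves of the complex great circle.
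\end{lemma}

\begin{proof}
Near $v_1$ use $q=dx'/dy=s+iZ$, so that we may take $X=\p_y+q\cdot\p_{x'}+b\cdot\p_q$, with $b$ real for real $q$. Choose $x'$ so that $v_1$ is $q=0$ and the great circle through $v_0$ is the $q_1$-axis. Write $Z=(Z_1,Z')$.

The great circle through $s+iZ$ is the complexification of the line $s+\R Z$. For large $R$ and small $r$ it is transversal and passes close to $v_0$ whenever $q$ lies in the wedge
\[
\mathcal W=\{|s|\le r,\ 0<|Z|\le r,\ R|Z'|\le2Z_1\}.
\]
By Lemma~\ref{circles}, the given element continues to a function $u$ defined near $\{p\}\times\mathcal W$. The neighbourhood of $p$ may shrink as $Z\to0$. We show that it need not, and that $u$ is bounded on a smaller wedge.

\emph{Step 1: the sweeping function.} Let $G_0(Z)$ be smooth on $Z_1>0$ and homogeneous of degree one. We require it to be positive for $R|Z'|<Z_1$, and equal to $Z_1-R|Z'|$ for $2R|Z'|\geq Z_1$. Put $G=G_0+|Z|^2$, and for $\sigma>0$ define
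\[
\rho=\frac y\eps+\frac{2|x'|^2}{r_1^2}+\frac{2|s|^2}{r^2}+\Psi(G),\qquad\Psi(G)=\sigma G^{-1/2}-\Lambda G^{1/2}.
\]
We work in the region
\[
|y|\le2\eps,\qquad|x'|\le r_1,\qquad|s|\le r,\qquad|Z|\le\delta,\qquad Z_1>0,\qquad G>0 .
\]
The constants are chosen in the following order. First $\Lambda$ is large. Then $\delta$ is so small that $\Lambda G^{1/2}<1$ and $q\in\mathcal W$ in the region. Then $r_1$, and finally $\eps$, are small, so that in particular $u$ is defined on the part $|Z|=\delta$. Nothing will depend on $\sigma$.

The paths are the rays in $Z$, followed inward from $|Z|=\delta$. Along them $\rho$ increases, because $\Psi'<0$ and $Z\cdot G_Z=G+|Z|^2>0$. The set
\[
\mathcal K_\sigma=\{y\ge0,\ \rho\le1\}
\]
is compact, and meets the boundary of the region only where $|Z|=\delta$. Put $T=\sigma G^{-1/2}+\Lambda G^{1/2}$. On $\mathcal K_\sigma$ we have
\[
\rho>-1,\qquad T\le3,\qquad\Psi'=-\frac T{2G},\qquad0<\Psi''\le\frac{3T}{4G^2}.
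\]

\emph{Step 2: the outer part, $2R|Z'|>Z_1$.} Here we check Definition~\ref{concave}(i). The Hessian of $G_0$ vanishes on the complex span of $e_1$ and $Z$. Take a unit vector $\gamma$ in this span with $\rho_q\cdot\gamma=0$. Then $|\Psi'G_Z\cdot\gamma|=|\rho_s\cdot\gamma|\le4/r$. Since $G\Psi'^2\geq\Lambda^2/4$,
\[
4\rho_{q\bar q}(\gamma,\bar\gamma)=\frac4{r^2}+\Psi''|G_Z\cdot\gamma|^2+2\Psi'\le\frac4{r^2}+\Big(\frac{96}{r^2\Lambda^2}-2\Big)|\Psi'| .
\]
This is negative for large $\Lambda$, because $|\Psi'|\ge\Lambda^2/2$.

\emph{Step 3: the inner part, $2R|Z'|\le Z_1$.} Here we check Definition~\ref{concave}(ii). If $\xi\ne0$ and $\xi\cdot a=0$, then $\xi\cdot\p_qa=\xi'$ is nonzero and annihilates $Z$, while $\rho_q\cdot Z\neq0$. This is the first condition.

In this part $G$ is comparable to $|Z|$. Hence $|Z|^j|\p_Z^j\rho|\lesssim T$ for $j=1,2$, and $|Z|=o(T)$. Here and below, $o(1)$ is as small as we please by our order of choices, and $O(\cdot)$ is uniform in $\eps$ and $\sigma$.

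Take $\alpha=\re b-2i\lambda Z$ with $\lambda\in\C$. Since $\im b=O(|Z|)$,
\[
L=\p_y+q\cdot\p_{x'}+(O(1)-i\lambda Z)\cdot\p_s+(\lambda Z+O(|Z|))\cdot\p_Z .
\]
As $Z\cdot\rho_Z=-\frac12T(1+o(1))$, the equation $L\rho=0$ has the solution
\[
\lambda=\frac{2+o(1)}{\eps T},
\]
and then $\alpha=O(1/\eps)$. Using $\rho_{ZZ}(Z,Z)\le(\frac34+o(1))T$, we find
\[
\cH\rho\le(\tfrac34+o(1))T|\lambda|^2+O(1+|\lambda|T)=\frac{3+o(1)}{\eps^2T}.
\]
Next, $D=\bar\alpha\cdot\p_{x'}+(\bar Lb)\cdot\p_q$, where $\bar Lb=O(1+|\alpha|)$ and $\im\bar Lb=O(|Z|(1+|\lambda|))$. Therefore
\[
2\re\Omega_\xi(D)=2\xi'\cdot\im\alpha+O(1/\eps)=-4(\re\lambda)\,\xi'\cdot Z+O(1/\eps).
\]
Suppose merely that $\Omega_\xi(X)=O(1)$. Taking real parts gives $\xi'\cdot Z=1/(2\eps)+O(1)$, so that $2\re\Omega_\xi(D)=-(4+o(1))/(\eps^2T)$. We conclude that
\begin{equation}\label{negative}
\cL(\xi,\alpha)\le-\frac1{2\eps^2T}\le-\frac1{6\eps^2}.
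\end{equation}
Thus $\rho$ is concave throughout $\mathcal K_\sigma$. By sweeping, $u$ extends to a neighbourhood of $\mathcal K_\sigma$ for every $\sigma>0$.

\emph{Step 4: a bound.} The vector $U=(u,1)$ satisfies a homogeneous system $XU=-A_1U$. Suppose that $(1-\rho)|U|$ attains its maximum over $\mathcal K_\sigma$ at a point with $y>0$ and $|Z|<\delta$. This point is not in the outer part, by Step 2 and the plurisubharmonicity of $\log|U|$ in $q$.

In the inner part, the first derivative test gives $\la dU,U\ra/|U|^2=k\,\Omega_\xi$ for some real $\xi$, with $k=2/(1-\rho)\geq1$. The equation gives $\Omega_\xi(X)=O(1)$. Take $\alpha$ as in Step 3. We have
\[
\cH|U|^2=2\re\la\cH U,U\ra+|LU|^2+|\bar LU|^2,\qquad\cH U=-(\bar LA_1)U-A_1\bar LU-DU .
\]
Absorbing the term $A_1\bar LU$, we get
\[
\cH|U|^2/|U|^2\geq-2k\re\Omega_\xi(D)-C(1+|\alpha|).
\]
On the other hand $L\rho=0$, so the second derivative test gives $\cH|U|^2/|U|^2\le k\cH\rho$. Hence $\cL\geq-O(1/\eps)$, which contradicts \eqref{negative}.

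The maximum is therefore attained where $y=0$ or $|Z|=\delta$, and so it is bounded independently of $\sigma$. Letting $\sigma\to0$, we see that $u$ is holomorphic and bounded on a wedge
\[
\{|s|<r',\ |Z|<\delta,\ R|Z'|<Z_1\},
\]
uniformly for $x$ in a neighbourhood of $p$.

\emph{Step 5: the edge.} As $Z\to0$, $u$ has a weak-$*$ boundary value in $L^\infty$. This solves \eqref{transport} in the sense of distributions and vanishes for $y<0$, so it equals $u^\sharp$. The other half of the great circle gives the opposite wedge, with the same boundary value.

The edge-of-the-wedge theorem \cite{Ru} states that bounded holomorphic functions on opposite wedges with equal boundary values have a common holomorphic extension. The extension is defined on a neighbourhood of the edge depending only on the wedges, and satisfies the same bound. We apply it for almost every $x$, and conclude by Lemma~\ref{interp} and continuity in $x$.
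\end{proof}

We can now prove the first main result.

\begin{theorem}\label{contthm}
Suppose that Assumption~\ref{basic} and \eqref{convex} hold, and that $F$ is fibre-analytic over a neighbourhood of $p$. Let $u$ be a smooth solution of \eqref{transport} near $(p,e)$ which vanishes for $y\le0$. Then $u$ agrees near $(p,e)$ with a fibre-analytic solution which is defined on the whole fibres over a neighbourhood of $p$ and vanishes for $y\le0$.
\end{theorem}

\begin{proof}
By Lemma~\ref{aperture}, $u$ is an element at $(p,e)$. Lemma~\ref{wedge} with $v_0=e$ shows that $u^\sharp$ is fibre-analytic at every transversal direction. It remains to cross the equator $\{v_n=0\}$.

Near the equator write $v=(\theta\cos\beta,\sin\beta)$, with $\theta\cdot\theta=1$. For real $\theta$, the complex variable $\beta$ parametrises a transversal complex great circle. Fix a small $\delta>0$. By Lemmas~\ref{circles} and \ref{wedge}, the element $u^\sharp$ at $\beta=\delta$ continues along both halves of the circle $|\beta|=\delta$, and both continuations arrive at $u^\sharp$ at $\beta=-\delta$. We obtain a single valued solution near the compact set
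\[
\{p\}\times\{\theta\in S^{n-2},\ |\beta|=\delta\}.
\]

For $\theta$ near $e$ this solution is $u$, because $u=u^\sharp$ at the transversal directions near $e$. There it is holomorphic in $|\beta|\le\delta$. So for each $x$ near $p$, its Laurent coefficients of negative index in $\beta$ vanish for $\theta$ near $e$. They are analytic on $S^{n-2}$, which is connected since $n\geq3$, and hence they vanish identically.

The solution therefore extends to $|\beta|\le\delta$ for all $\theta$. Together with $u^\sharp$ on the two remaining caps, this gives the required extension.
\end{proof}

\section{Application to injectivity of the X-ray transform}

To treat weighted functions and tensor fields together, we describe the admissible sources and potentials abstractly.

\begin{definition}\label{exact}
{\bf (Exact pairs)} Let $E_0$ and $E_1$ be vector bundles of finite rank over $N$, whose fibres at $x$ are spaces of analytic vector valued functions on $S_xN$, and which have fibre-analytic local frames. The pair is exact if $X+A$ maps smooth sections of $E_0$ to sections of $E_1$, and
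\[
\omega(a)\,u\in E_{1,x}\ \Longrightarrow\ u\in E_{0,x}
\]
for every complex covector $\omega\neq0$ at $x$ and every analytic function $u$ on $S_xN$.
\end{definition}

\begin{lemma}\label{examples}
The following pairs are exact.
\begin{enumerate}[(i)]
\item $E_0=0$, and $E_1$ consists of the functions $\phi(x,v)f(x)$, where $\phi$ is a given invertible fibre-analytic matrix weight.
\item $E_0=\mathcal P_{m-1}$ and $E_1=\mathcal P_m$, where $\mathcal P_m$ denotes the polynomials of degree at most $m$ on the unit spheres of a smooth metric. Here $X$ generates unit speed curves with $\nabla_t\dot\gamma=Y(\gamma,\dot\gamma)$, the force $Y$ has degree at most two in $\dot\gamma$, and $A$ has degree at most one.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $n\geq3$, the function $\omega(a)$ has a real zero. This proves (i).

In (ii), $X+A$ raises the degree by at most one. Suppose that $P=\omega(v)u$ has degree at most $m$. On the hyperplane $\ker\omega\subset\C^n$ the polynomial $v\cdot v-1$ is irreducible, unless $n=3$ and $\omega\cdot\omega=0$. In that case it equals $(v_3-1)(v_3+1)$ in suitable real orthonormal coordinates.

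In either case it has no repeated factor, and each component of its zero set contains a real point. The polynomial $P$ vanishes on the component near that point, and so on all of it. Thus $P=\omega(v)Q+(v\cdot v-1)Q'$ with $\deg Q\le m-1$, and $u=Q$.
\end{proof}

\begin{definition}
{\bf (X-ray transform)} A family of curves consists of a hypersurface $\Gamma\subset SN$ transversal to $X$ and a continuous function $T>0$ on $\Gamma$, such that the trajectory starting at each $\gamma\in\Gamma$ exists on $[0,T(\gamma)]$. Let $F$ be smooth and vanish over a neighbourhood of the end points of each curve. Solve \eqref{transport} along each trajectory with $u(\gamma,0)=0$, and set
\[
\cX F(\gamma)=u(\gamma,T(\gamma)).
\]
\end{definition}

\noindent For $A=0$ and $F=\phi f$ this is the transform of the introduction. Near each point of a trajectory, $(\gamma,t)$ are local coordinates on $SN$, and we regard $u$ as a function there. The vertical space at time $t$ projects to a subspace $V_t\subset T_\gamma\Gamma$ of dimension $n-1$. As usual, $\gamma$ has no conjugate points if $V_t\cap V_{t'}=0$ for $t\neq t'$.

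We now state the second main result.

\begin{theorem}\label{mainthm}
Suppose that Assumption~\ref{basic} holds and that $(E_0,E_1)$ is exact. Let $\Gamma$ be a connected family of curves without conjugate points. Let $F$ be a smooth section of $E_1$ such that $\cX F=0$ on $\Gamma$, and suppose that one curve of $\Gamma$ misses $\pi(\supp F)$. Then near every point of every trajectory of $\Gamma$, the solution $u$ is a smooth section of $E_0$.

In particular, if $F=\phi f$ with $\phi$ invertible and fibre-analytic, then $f$ vanishes on all curves of $\Gamma$.
\end{theorem}

We give two corollaries before the proof. A compact domain $M\subset N$ is called \emph{simple} for $X$ if every trajectory leaves it in both time directions, there are no conjugate points in $M$, and $\p M$ is strictly convex. The last condition means that $X^2y<0$ at all directions tangent to $\p M$, where $y$ is a boundary defining function which is positive inside.

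\begin{corollary}\label{simplecor}
Let $M$ be simple for $X$, let $(E_0,E_1)$ be exact, and let $F$ be a smooth section of $E_1$ over $M$. The transform of $F$ over the maximal curves in $M$ vanishes if and only if $F=(X+A)w$ for a smooth section $w$ of $E_0$ which vanishes over $\p M$.
\end{corollary}

\begin{remark}
By Lemma~\ref{examples}(i), the transform with any nonvanishing fibre-analytic weight is injective on smooth functions on every smooth simple Riemannian manifold of dimension $n\geq3$. The same holds on simple fibre-analytic Finsler manifolds. In the Riemannian case the normal operator is elliptic on a simple extension. The kernel in $L^2$ therefore consists of smooth functions, and the finite dimensional kernel in the stability estimate of \cite{HU} is trivial for these metrics and weights.
\end{remark}

\begin{remark}
By Lemma~\ref{examples}(ii), tensor tomography of every order holds on every smooth simple magnetic system or Gaussian thermostat with $n\geq3$, with an arbitrary connection and Higgs field. For $m=2$ and $A=0$ this is the s-injectivity of the magnetic ray transform, which was proved in \cite{DPSU} under a curvature bound, for analytic systems, and generically.

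It is shown in \cite{DPSU} that s-injectivity at a simple system implies local rigidity: for large $k$, two systems sufficiently $C^k$-close to it which have the same boundary action function are gauge equivalent. This now applies at every smooth simple magnetic system with $n\geq3$.
\end{remark}

The local part of the argument does not involve conjugate points. This gives the following result, in which they may have any order and any singularities.

\begin{corollary}\label{convexcor}
Suppose that $\psi\in C^\infty(N)$ satisfies $X^2\psi>0$. Let $\phi$ be invertible and fibre-analytic, and let $f\in C_c^\infty(N)$. Suppose that through each point of $\supp f$ there passes a curve of $\Gamma$ with $X\psi=0$ at that point. If $\cX(\phi f)=0$ on $\Gamma$, then $f=0$.
\end{corollary}

\noindent Only an arbitrarily small neighbourhood of one tangent direction is used at each point, rather than all the tangent directions as in \cite{UV,PSUZ}.

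The proofs need one more lemma.

\begin{lemma}\label{ucp}
In the situation of Theorem~\ref{contthm}, suppose that $(E_0,E_1)$ is exact and that $F$ is a section of $E_1$. Then $u$ is a smooth section of $E_0$ near $(p,e)$.
\end{lemma}

\begin{proof}
Replace $u$ by the extension given by Theorem~\ref{contthm}. Let $\mathsf P$ be the orthogonal projection onto $E_{0,p}$ in $L^2(S^{n-1})$. It is an isomorphism on $E_{0,x}$ for $x$ near $p$. After subtracting a section of $E_0$ which vanishes for $y\le0$, we may assume $\mathsf Pu(x,\cdot)=0$. We show that then $u=0$ over a neighbourhood of $p$.

Choose new coordinates centred at $p$ in which $\supp u\subset\{x^n\geq c|x|^2\}$, and normalise $X=v\cdot\p_x+b\cdot\p_v$. Write $F=\phi(x,v)f(x)$, where the columns of $\phi$ form a frame of $E_1$. Take $r$ so small that everything is holomorphic on $\Sph_{4r}$.

We first claim that
\begin{equation}\label{algebraic}
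|f_0|\le C\|(\omega\cdot v)g-\phi(p,\cdot)f_0\|_{L^2(\Sph_r)}
\end{equation}
for all constant vectors $f_0$, all $\omega\in\C^n\setminus0$, and all holomorphic $g$ with $\mathsf Pg=0$. Otherwise there is a sequence with $|\omega_j|=|f_j|=1$ along which the right side tends to zero. We may assume that $\omega_j$ and $f_j$ converge. The functions $(\omega_j\cdot v)g_j$ are locally bounded. So are the $g_j$, by the maximum principle on small discs whose boundaries avoid the limiting zero set. A limit satisfies $(\omega\cdot v)g=\phi(p,\cdot)f_0$ and $\mathsf Pg=0$. By exactness $g=0$, and then $f_0=0$, a contradiction.

Let $\chi(x)$ be a cutoff with small support, equal to $1$ near $p$. Put $U=e^{-\tau x^n}\chi u$ and $f_\tau=e^{-\tau x^n}\chi f$. Terms in which $\chi$ is differentiated are $O(e^{-c\tau})$. Take the Fourier transform in $x$ and apply \eqref{algebraic} with $\omega=\tau e_n+i\xi$. The term $(\phi(x,\cdot)-\phi(p,\cdot))f_\tau$ is absorbed, and $b\cdot\p_vU$ is bounded by Cauchy's estimate. We get
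\begin{equation}\label{fbound}
\|f_\tau\|\lesssim\|U\|_{L^2(\R^n\times\Sph_{2r})}+e^{-c\tau}.
\end{equation}

Next let $\varpi(v)\ge0$ be smooth and vanish exactly on $\overline{\Sph_{2r}}$. Put $\Phi=x^n+\eps\varpi$ and $h=1/\tau$. In \eqref{bracket} we have $\omega=e_n+i\xi$, and we choose $\alpha_j=-\omega\cdot\p_{q_j}v$. Since $v$ and the vectors $\p_{q_j}v$ span $\C^n$,
\[
[p_X+\alpha\cdot l]+|p_X|^2=2\sum_j|\omega\cdot\p_{q_j}v|^2+|\omega\cdot v|^2+O(\eps\la\xi\ra^2)\geq c\la\xi\ra^2
\]
on $\Sigma_\Phi$ for small $\eps$. Thus Lemma~\ref{carleman} applies at every point. The local estimates can be summed with a partition of unity, whose commutators are $O(h)$.

Apply the result to $W=e^{-\tau\eps\varpi}\chi_1U$, where $\chi_1\in C_c^\infty(\Sph_{4r})$ equals $1$ on $\Sph_{3r}$. With \eqref{fbound} this gives
\[
\tau^{1/2}\|W\|\lesssim\|f_\tau\|+\|W\|+e^{-c\tau}\lesssim\|W\|+e^{-c\tau}.
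\]
Hence $\|W\|\lesssim e^{-c\tau}$ as $\tau\to\infty$, and $u=0$ where $\chi=1$ and $x^n<c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Call $\gamma\in\Gamma$ \emph{good} if the conclusion holds along it. The good curves form a nonempty open set. If some curve is not good, then there is a coordinate ball $\{\varrho<0\}\subset\Gamma$ of good curves with a curve $\gamma_0$ on its boundary which is not good. Regard $\varrho$ as a first integral near the trajectory of $\gamma_0$. As there are no conjugate points, $V_t+V_{t'}=T_{\gamma_0}\Gamma$ for $t\ne t'$. So the vertical differential of $\varrho$ vanishes at no more than one time $t_0$.

Near the point of the trajectory at any time $t\neq t_0$, the set $\{\varrho<0\}$ meets each fibre in a nonempty connected open set. On this set $u$ agrees with a unique element $w(x)\in E_{0,x}$, which is smooth in $x$. By analyticity $(X+A)w=F$ on the whole fibre. Thus $u-w$ solves the homogeneous equation near the trajectory.

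Both $u$ and $w$ vanish near the two ends, since $\cX F=0$. Therefore $u=w$ near all times $t\ne t_0$. It remains to consider an interior time $t_0$, with corresponding point $(p,e)$.

After adding to $\varrho$ a large multiple of the squared distance to $\gamma_0$, we may assume that $\varrho$ is strictly convex in $q$ near $(p,e)$. Let $y(x)$ be its minimum over the fibre, attained at $q(x)$. Then $y(p)=0$ and $dy(p)=d_x\varrho\neq0$.

In coordinates with $X=\p_t+q\cdot\p_{x'}+b\cdot\p_q$, differentiation of $X\varrho=0$ gives $X\varrho_q=-\varrho_{x'}$ at $(p,e)$. This is nonzero, since otherwise $X\varrho=0$ would force $d\varrho=0$. Hence $y\le-c(t-t_0)^2$ along $\gamma_0$, and \eqref{convex} holds.

Elements of $E_{0,x}$ are determined by a finite jet at $q(x)$. Applying a smooth left inverse of this jet map to the jet of $u$, we obtain a smooth section $w_1$ of $E_0$ near $p$. Where $y<0$, it agrees with $u$ on the convex set $\{\varrho(x,\cdot)<0\}$. So $(X+A)w_1=F$ for $y\leq0$, and $w_1=w$ near $\gamma_0(t)$ for small $t-t_0\neq0$.

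By \eqref{convex}, a trajectory through a point near $(p,e)$ with $y\le0$ stays in $\{y\le0\}$ in one time direction until it reaches the region where $u=w=w_1$. Hence $u-w_1=0$ for $y\le0$. Lemma~\ref{ucp} shows that $u-w_1$ is a section of $E_0$ near $(p,e)$. Thus $\gamma_0$ is good, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{simplecor}]
One implication is immediate. For the other, we first reduce to the case that $F$ vanishes to infinite order at $\p M$.

Suppose that $F=y^jF_j$ with $F_j$ a smooth section of $E_1$. Integration over short curves near $\p M$ shows that $F_j$ vanishes at the directions tangent to $\p M$. So over $\p M$ we have $F_j=dy(a)\,w_j$ with $w_j$ analytic in the fibre, and $w_j$ is a smooth section of $E_0$ by exactness. Extend it into $M$. Subtracting $(X+A)(y^{j+1}w_j)/(j+1)$ makes $F$ vanish to order $j+1$ and does not change the transform. Induction and Borel's lemma complete the reduction.

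Now extend $F$ by zero to a slightly larger simple domain $M_1$. Each component of the family of maximal curves in $M_1$ contains short curves which miss $M$. By Theorem~\ref{mainthm}, $u$ is locally a section of $E_0$. Since the fibres are connected, it is a section $w$ of $E_0$. Over $\p M$ it vanishes at the inward directions, and hence at all directions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{convexcor}]
If $f\neq0$, let $p$ be a maximum point of $\psi$ on $\supp f$. If $d\psi(p)=0$, then $p$ is a strict local minimum of $\psi$ and so is isolated in $\supp f$, which is impossible. Put $y=\psi(p)-\psi$, and let $e$ be the direction at $p$ of the given curve.

The function $y$ is strictly concave along all curves. So a point with $y\le0$ is joined to one end of its curve within $\{y\le0\}$, and $u=0$ there. Lemma~\ref{ucp} gives $u=0$ near $(p,e)$. Then $f=0$ near $p$, a contradiction.
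\end{proof}

\section{Conclusion}

In dimension three or higher, the support theorems of the analytic theory hold for smooth sources as soon as the curves and weights are analytic in the direction. This hypothesis cannot be reduced to smoothness. Indeed, take Boman's function and weight in the plane \cite{Bo}, and extend them independently of the other variables, modifying the weight near the directions orthogonal to the plane. The integrals over nearly horizontal lines vanish, and the conclusion of Theorem~\ref{mainthm} fails. Note also that our proof uses analyticity on the whole sphere of directions, including those for which there are no data.

The restriction $n\geq3$ enters when we cross the equator in Theorem~\ref{contthm} and when we verify exactness. We make no claim for surfaces. The argument is also qualitative. With a small aperture some singularities are invisible, and we have not estimated the resulting modulus of stability.

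Finally, our results concern linear transforms, and they do not settle Michel's boundary rigidity conjecture for smooth metrics. Comparing two different smooth metrics produces weights which depend on both geodesic flows, and these are not fibre-analytic in general.

\end{document}
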